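\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[unicode,pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Coker}{\mathrm{Coker}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\red}{\mathrm{red}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\ka{\mathfrak{a}}
\def\kb{\mathfrak{b}}
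\def\A{\mathbb A}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}

\begin{document}

\title[On the resolutions that extend to the ambient variety]{On the resolutions of singularities that extend to the ambient variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a subvariety of a smooth variety $X$ in characteristic~$0$. We determine which resolutions of $Y$ are induced by embedded resolutions, and we solve the analogous problem for compactifications of affine varieties. We deduce that every smooth projective variety is a divisor in a smooth projective rational variety, and that it is an exceptional divisor over a smooth point exactly when it is ruled. In any characteristic, we show that resolution of singularities implies weak embedded resolution.
\end{abstract}
\maketitle

\section*{Introduction}

Embedded resolution of singularities turns a subvariety $Y$ of a smooth variety~$X$ into a smooth subvariety $Y'$ of a smooth modification $X'$ of $X$. It gives no control on which smooth model $Y'$ of $Y$ comes out. This article deals with the reverse problem, in which $Y'$ is prescribed and $X'$ is to be found.

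There is an evident obstruction. The normal bundle of $Y$, which is given on the open set that one does not modify, must extend to a vector bundle on $Y'$. The theorems of \S\S\ref{introres}--\ref{introp} all come from the fact that any such extension, once twisted enough by the boundary, is the normal bundle of $Y'$ in a modification of $X$. The base field $k$ is algebraically closed, and has characteristic $0$ in \S\S\ref{introres}--\ref{introcomp}.

\subsection{Embedded resolutions}
\label{introres}

Let $Y\subsetneq X$ be a closed subvariety of a smooth quasi-projective variety, and let $Z\subsetneq Y$ be a closed subset. We say that a resolution $f:Y'\to Y$ is \textit{embedded away from $Z$} if there is a resolution $X'\to X$ that is an isomorphism above $X\setminus Z$, and in which the strict transform of $Y$ is isomorphic to~$Y'$ over $Y$.

Hironaka \cite{Hironaka} has shown that some resolution of $Y$ is embedded away from $\Sing(Y)$. The resolutions produced by his method are in general far from minimal, already for surfaces. For rational double and triple points, embedded resolutions with minimality properties have been constructed by toric methods in \cite{MP} and \cite{KPT}. In answer to a question of Teissier, Tevelev \cite{Tevelev} has proven that an embedded resolution is induced by a toric morphism after a suitable re-embedding. These works leave open the question of which resolutions are embedded in a given ambient variety. Our first theorem answers it.

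\begin{thm}[Theorem \ref{criterion}]
\label{thA}
A resolution $f:Y'\to Y$ is embedded away from $Z$ if and only if it is the blow-up of a subscheme $C\subset Y$ with support in $Z$ such that the normal bundle of $Y\setminus C$ in $X$ extends to a vector bundle on $Y'$.
\end{thm}

The condition on the normal bundle is automatic for hypersurfaces, for local complete intersections and for surfaces. For instance, the minimal resolution of a normal surface $Y$ is embedded away from $\Sing(Y)$, whatever the ambient variety. Moreover, every resolution is embedded away from some $Z$ (see Corollary \ref{automatic}). On the other hand, the condition may fail in codimension $2$ (see Proposition \ref{segre}).

The proof uses a dilatation along $Y'$, in the manner of N\'eron's smoothening process \cite[Chapter 3]{BLR}, which deals with sections over a discrete valuation ring. The closest earlier result is due to Novacoski and Spivakovsky \cite[\S 3.1]{NS}. Given a prime ideal $\mathfrak p$ of a local domain $R$ such that $R_{\mathfrak p}$ and $R/\mathfrak p$ are regular, they make $R$ regular by local blow-ups along a valuation, without changing $R/\mathfrak p$. They may invert any element outside of $\mathfrak p$, so that the normal bundle plays no role for them. We need a single blow-up that works at all the points of $Y'$ and whose centre lies in a prescribed divisor. It is constructed in Proposition \ref{key}.

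\subsection{Divisors in rational varieties}
\label{introrat}

A smooth projective variety $Y$ of dimension~$d$ embeds in $\P^{2d+1}$. One cannot do much better with projective spaces: by Barth's theorem \cite{Barth}, an irregular variety does not embed in $\P^{2d-1}$. How small can the codimension be if any smooth projective rational variety is allowed as an ambient space? Applying Hironaka's theorem to a generic projection shows that some blow-up of $Y$ is a divisor in such a variety. This settles the case of curves. We show in all dimensions that there is no need to blow up $Y$.

\begin{thm}[Theorem \ref{rational}]
\label{thB}
Every smooth projective variety of dimension $d$ embeds in a smooth projective rational variety of dimension $d+1$.
\end{thm}

The rational variety may be chosen to have a birational morphism to $\P^{d+1}$. It may also be chosen to be a compactification of $\A^{d+1}$ (see Corollary \ref{affinespace}). We know of no earlier instance of Theorem \ref{thB} for $d\geq 2$. It is a particular case of Theorem~\ref{model}, according to which any smooth projective model of a subvariety lies in a smooth projective model of the ambient variety.

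Abhyankar \cite{Abhyankar} has shown that the divisors contracted by a birational morphism to a smooth variety are ruled. The converse is clear up to birational equivalence. We prove it up to isomorphism.

\begin{thm}[Theorem \ref{ruled}]
\label{thC}
A smooth projective variety of dimension $d\geq 1$ is ruled if and only if it is isomorphic to an exceptional divisor of a resolution $X\to\P^{d+1}$ that is an isomorphism above the complement of a point.
\end{thm}

\subsection{Compactifications}
\label{introcomp}

Let $V$ be a smooth closed subvariety of dimension $d\geq 1$ and codimension $c\geq 1$ in a smooth affine variety $U$. Let $Y$ be a smooth projective variety containing $V$ as the complement of an ample divisor. We say that $Y$ \textit{extends to $U$} if it is the closure of $V$ in a smooth projective compactification of $U$.

\begin{thm}[Theorems \ref{compact} and \ref{range}]
\label{thD}
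The compactification $Y$ extends to $U$ if and only if the normal bundle of $V$ in $U$ extends to a vector bundle on $Y$. For fixed $c$ and $d$, this is the case for all $(U,V,Y)$ if and only if $c=1$ or $c\geq d$.
\end{thm}

When $c\geq d$, the normal bundle is extended by means of Suslin's cancellation theorem \cite{Suslin}. The counterexamples for $2\leq c<d$ combine the congruence on Chern numbers given by the Riemann--Roch theorem with Koll\'ar's construction \cite{Trento} of hypersurfaces whose curves have very divisible degrees. Complements of hypersurfaces of this kind have been used by Asok, Fasel and Hopkins \cite{AFH} to obstruct the algebraization of topological vector bundles.

\subsection{Positive characteristic}
\label{introp}

Proposition \ref{key} holds in all characteristics. It produces an ambient variety that is smooth along $Y'$, and we appeal to resolution of singularities only away from $Y'$. Let $(R_n)$ be the statement that every quasi-projective variety of dimension $n$ over $k$ has a resolution that is an isomorphism above its smooth locus. It holds in characteristic $0$ by \cite{Hironaka}, and for $n\leq 3$ in all characteristics, the case $n=3$ being due to Cossart and Piltant \cite{CP1,CP2}. Thus, in positive characteristic, Theorem \ref{thA} remains true for surfaces in threefolds, and Theorems \ref{thB} and \ref{thC} remain true for surfaces. We also obtain the next result.

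\begin{thm}[Theorem \ref{implies}]
\label{thE}
Let $Y\subsetneq X$ be a closed subvariety of dimension $d$ of a smooth quasi-projective variety of dimension $n$. If $(R_d)$ and $(R_n)$ hold, then $Y$ has a resolution that is embedded away from $\Sing(Y)$.
\end{thm}

This is embedded resolution in the weak sense, since no claim is made on the exceptional divisor. For $d=3$ and any $n$, we get unconditionally an ambient variety that is smooth along the strict transform. We are not able to make it smooth elsewhere, so embedded resolution of threefolds in positive characteristic is not settled here.

\subsection{Structure of the article}

The blow-up on which everything rests is constructed in \S\ref{secsmooth}. Theorems \ref{thA} and \ref{thE} are derived from it in \S\ref{secres}, and Theorems \ref{thB} and \ref{thC} in \S\ref{secrat}. Compactifications are the subject of \S\ref{seccomp}, where Theorem \ref{thD} is proven.

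\subsection{Notation and conventions}

From now on, the algebraically closed field $k$ has arbitrary characteristic unless stated otherwise. Varieties are integral, separated and of finite type over $k$. A \textit{resolution} is a projective birational morphism whose source is a smooth variety. A variety is \textit{ruled} if it is birational to a product $W\times\P^1$.

We abbreviate ``simple normal crossing'' to \textit{snc}. An snc divisor in a regular scheme is \textit{transverse} to a regular closed subscheme $Y$ if, at each point of $Y$, there is a regular system of parameters $(u_1,\dots,u_s,t_1,\dots,t_c)$ such that $Y$ is defined by the~$t_j$ and the divisor by a monomial in the $u_i$.

\section{Smoothing a scheme along a subscheme}
\label{secsmooth}

In \S\S\ref{equations}--\ref{blowup}, we fix an integral Noetherian scheme $X$, an effective Cartier divisor $G\subset X$, and an integral closed subscheme $Y\subset X$ not contained in $G$, with ideal sheaf $\cI$. We set
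$$D:=G\cap Y,\qquad U:=X\setminus G,\qquad V:=Y\setminus D.$$
We assume that $V\hookrightarrow U$ is a regular immersion. We also fix a vector bundle $\cE$ on~$Y$ and an isomorphism $(\cI/\cI^2)|_V\simeq\cE|_V$.

Our plan is to adjoin to $\cO_X$ equations of $Y$ with poles along $G$. The equations are chosen in \S\ref{equations}, and the resulting blow-up is studied in \S\ref{blowup}.

\subsection{Equations with poles}
\label{equations}

We view $\cI(lG)=\cI\cdot\cO_X(lG)$ as a subsheaf of the sheaf of rational functions on $X$, and we set $\cI(*G):=\bigcup_l\cI(lG)$. The sheaves $\cI^2(*G)$ and $\cE(*D)$ are defined similarly. The chosen isomorphism gives rise to an exact sequence of $\cO_X$-modules
$$0\to\cI^2(*G)\to\cI(*G)\xrightarrow{\ \theta\ }\cE(*D)\to 0.$$

\begin{lem}
\label{lattice}
For all $m\gg0$, there is a coherent subsheaf $\cF\subset\cI(*G)$ such that:
\begin{enumerate}[(i)]
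\item $\cI^2(lG)\subset\cF\subset\cI(lG)$ for some $l\geq 1$;
\item $\theta(\cF)=\cE(mD)$;
\item $\cI(G)\subset\cF$;
\item $\cF\cap\Ker(\theta)\subset\cF^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The sheaves $\cE$, $\theta(\cI)$ and $\cI\cap\cI^2(*G)$ are coherent. As $X$ is Noetherian, there is an integer $e\geq 0$ such that
\begin{equation}
\label{three}
\cE\subset\theta(\cI(eG)),\qquad \theta(\cI)\subset\cE(eD),\qquad \cI\cap\cI^2(*G)\subset\cI^2(eG).
\end{equation}
Let $m>4e$, and define
$$\cF:=\cI((m+e)G)\cap\theta^{-1}(\cE(mD)).$$
Assertion (i) holds with $l=m+e$. The first inclusion of (\ref{three}) gives (ii). The second one shows that $\cI((m-e)G)\subset\cF$, which implies (iii). Since $m+2e\leq 2(m-e)$, the third one yields
$$\cF\cap\Ker(\theta)\subset\cI^2((m+2e)G)\subset\big(\cI((m-e)G)\big)^2\subset\cF^2,$$
which is (iv).
\end{proof}

\subsection{The blow-up}
\label{blowup}

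The next proposition is the main result of \S\ref{secsmooth}.

\begin{prop}
\label{key}
For all $m\gg0$, there is a blow-up $\pi:X'\to X$ whose centre has support $D$, and such that the strict transform $Y'$ of $Y$ has the following properties.
\begin{enumerate}[(i)]
\item The morphism $Y'\to Y$ is an isomorphism.
\item The immersion $Y'\hookrightarrow X'$ is regular, with conormal bundle $\cE(mD)$.
\item If $Y$ is regular, then $X'$ is regular along $Y'$.
\item If $Y$ is regular and $D_{\red}$ is snc, then $(\pi^*G)_{\red}$ is snc and transverse to $Y'$ at all the points of $Y'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cF$ and $l$ be as in Lemma \ref{lattice}, and let $\pi$ be the blow-up of
$$\ka:=\cO_X(-lG)+\cF(-lG).$$
As $\cI^2\subset\cF(-lG)\subset\cI$, this is an ideal of $\cO_X$ whose zero locus is $D$. Its image in~$\cO_Y$ is the invertible ideal $\cO_Y(-lD)$. Since $Y'$ is the blow-up of this image \cite[II, Corollary 7.15]{Hartshorne}, we get (i).

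Let $\Spec(A)\subset X$ be an affine open subset that meets $Y$ and on which $G$ has an equation $g$. Let $I$, $F$ and $E$ be the modules of sections of $\cI$, $\cF$ and $\cE$ on it. As $g^l$ generates $\ka\cdot\cO_Y$, the part of $Y'$ above $\Spec(A)$ lies in the chart of the blow-up on which $g^l$ generates $\ka$. The ring of this chart is
$$B:=A[F]\subset A[1/g],$$
and the ideal of $Y'$ in it is $P:=B\cap I[1/g]$.

One has $F\subset P$ and $B=A+FB$. It follows that $P=(A\cap P)+FB=I+FB$. Since $I\subset F$ by Lemma \ref{lattice} (iii), we deduce that
\begin{equation}
\label{generation}
P=FB=F(A+FB)=F+P^2.
\end{equation}
The map $\theta$ vanishes on $P^2\subset I^2[1/g]$. By (\ref{generation}) and Lemma \ref{lattice} (ii), it induces a surjection $P/P^2\to g^{-m}E$. By (\ref{generation}) and Lemma \ref{lattice} (iv), this surjection is injective. These isomorphisms glue, as they are all induced by $\theta$. They identify the conormal sheaf of $Y'$ with $\cE(mD)$.

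Consider now the natural surjection $\mathrm{Sym}_{B/P}(P/P^2)\to\bigoplus_jP^j/P^{j+1}$. It is bijective after inverting $g$, because $V\hookrightarrow U$ is a regular immersion. Its source has no $g$-torsion, because $P/P^2$ is a projective module over the domain $B/P=A/I$. It is therefore bijective. The immersion $Y'\hookrightarrow X'$ is thus quasi-regular, hence regular since $X'$ is Noetherian \cite[\S 16.9]{EGA}. This proves (ii), and (iii) follows.

To prove (iv), fix $y\in Y\cap\Spec(A)$. Choose $u_1,\dots,u_s\in\cO_{X,y}$ that lift a regular system of parameters of $\cO_{Y,y}$, and such that $g\equiv w\prod_iu_i^{a_i}$ modulo $\cI_y$ for some unit $w\in\cO_{X,y}$. By Lemma \ref{lattice} (iii), one has $I\subset gP$. Consequently, in $\cO_{X',y}$,
$$w\prod_iu_i^{a_i}=g(1+p)\quad\textrm{for some }p\in P\cdot\cO_{X',y}.$$
So $g$ is a monomial in the $u_i$, up to a unit of $\cO_{X',y}$. By (ii), the $u_i$ and a minimal set of generators of $P\cdot\cO_{X',y}$ form a regular system of parameters of $\cO_{X',y}$.
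\end{proof}

\subsection{Resolving the other singularities}

We record the form in which Proposition~\ref{key} will be applied. The statement $(R_n)$ was defined in \S\ref{introp}.

\begin{prop}
\label{main}
Assume $(R_n)$. Let $X$ be a quasi-projective variety of dimension~$n$, let $G\subset X$ be an effective Cartier divisor, and let $Y\subset X$ be a smooth closed subvariety not contained in $G$. Set $D:=G\cap Y$. Suppose that $X$ is smooth along $V:=Y\setminus D$, and that the conormal bundle of $V$ extends to a vector bundle $\cE$ on $Y$.
\begin{enumerate}[(i)]
\item For all $m\gg0$, there is a resolution $X'\to X$ that is an isomorphism above $X\setminus(\Sing(X)\cup D)$, such that the strict transform of $Y$ maps isomorphically to $Y$ and has conormal bundle $\cE(mD)$.
\item Suppose that $k$ has characteristic $0$, that $X\setminus G$ is smooth and that $D_{\red}$ is snc. Then there is a resolution $X'\to X$ that is an isomorphism above $X\setminus G$, such that the strict transform of $Y$ maps isomorphically to $Y$ and the reduced preimage of $G$ is an snc divisor transverse to it.
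\end{enumerate}
\end{prop}

\begin{proof}
Let $X_1\to X$ be the blow-up given by Proposition \ref{key}. The strict transform of $Y$ lies in the smooth locus of $X_1$. Applying $(R_n)$ to $X_1$ proves (i).

In case (ii), let $G_1\subset X_1$ be the reduced preimage of $G$. The open set where $X_1$ is smooth and $G_1$ is snc contains both $X_1\setminus G_1$ and the strict transform of $Y$. In characteristic $0$, the pair $(X_1,G_1)$ has a log resolution that is an isomorphism above this open set (\cite{Szabo}, see also \cite[Theorem 10.45]{KollarMMP}). This proves (ii).
\end{proof}

\section{Embedded resolutions}
\label{secres}

Throughout \S\ref{secres}, we let $X$ be a smooth quasi-projective variety of dimension $n$, and $Y\subsetneq X$ be a closed subvariety of dimension $d$. We prove Theorem \ref{thA} in \S\ref{parcriterion}, give examples in \S\ref{parexamples}, and prove Theorem \ref{thE} in \S\ref{parimplies}.

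\subsection{The criterion}
\label{parcriterion}

We start with a standard lemma.

\begin{lem}
\label{centre}
Let $f:W'\to W$ be a resolution of a quasi-projective variety that is smooth or is a normal surface. If $f$ is an isomorphism above an open subset $W^0\subset W$, then $f$ is the blow-up of a subscheme disjoint from $W^0$.
\end{lem}

\begin{proof}
Suppose that $W$ is smooth. By \cite[II, Theorem 7.17]{Hartshorne}, the morphism $f$ is the blow-up of an ideal $\kb$. As $W$ is locally factorial, we may divide $\kb$ by an invertible ideal and assume that its zero locus has codimension $\geq 2$. On $W^0$, the ideal $\kb$ is invertible, hence trivial.

Suppose that $W$ is a normal surface. The intersection matrix of the exceptional curves is negative definite. So there is an effective exceptional divisor $E$ such that $-E$ is $f$-ample. For $r\gg0$, the morphism $f$ is the blow-up of $f_*\cO_{W'}(-rE)\subset\cO_W$.
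\end{proof}

\begin{thm}
\label{criterion}
Assume $(R_n)$. Let $f:Y'\to Y$ be a resolution, and let $Z\subsetneq Y$ be a closed subset. The following assertions are equivalent.
\begin{enumerate}[(i)]
\item The resolution $f$ is embedded away from $Z$.
\item The resolution $f$ is the blow-up of a subscheme $C\subset Y$ with support in $Z$ such that the normal bundle of $Y\setminus C$ in $X$ extends to a vector bundle on $Y'$.
\end{enumerate}
If (ii) holds, if $k$ has characteristic $0$ and if $f^{-1}(C)_{\red}$ is snc, one may choose the resolution $\pi:X'\to X$ in (i) so that it is an isomorphism above $X\setminus C$ and $\pi^{-1}(C)_{\red}$ is an snc divisor transverse to $Y'$.
\end{thm}

\begin{proof}
Let $\pi:X'\to X$ be as in (i). By Lemma \ref{centre}, it is the blow-up of a subscheme $C_X\subset X$ with support in $Z$. Then $f$ is the blow-up of $C:=C_X\cap Y$. The normal bundle of $Y'$ in $X'$ extends that of $Y\setminus C$ in $X$, so that (ii) holds.

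Conversely, let $C$ be as in (ii). Let $X_1\to X$ be the blow-up of $C$, viewed as a subscheme of $X$, and let $G\subset X_1$ be the exceptional divisor. The strict transform of~$Y$ in $X_1$ is $Y'$, and $X_1\setminus G=X\setminus C$ is smooth. Applying Proposition \ref{main} to $(X_1,G,Y')$ proves (i), as well as the last assertion.
\end{proof}

\begin{cor}
\label{automatic}
Assume $(R_n)$, and let $f:Y'\to Y$ be a resolution.
\begin{enumerate}[(i)]
\item There is a closed subset $Z\subsetneq Y$ such that $f$ is embedded away from $Z$.
\item If $f$ is the blow-up of a subscheme $C\subset Y$, and if $Y$ is a local complete intersection or a surface, then $f$ is embedded away from $C$.
\item If $Y$ is a normal surface and $f$ is an isomorphism above its smooth locus, then $f$ is embedded away from $\Sing(Y)$.
\end{enumerate}
\end{cor}

\begin{proof}
Write $f$ as the blow-up of an ideal $\cJ\subset\cO_Y$. Choose an effective Cartier divisor $H\subset Y$ such that $Y\setminus H$ is smooth and has trivial normal bundle. As $f$ is also the blow-up of $\cJ(-H)$, assertion (i) follows from Theorem \ref{criterion}.

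If $Y$ is a local complete intersection, its normal bundle is defined on all of $Y$ and may be pulled back to $Y'$. If $Y$ is a surface, any vector bundle on $Y\setminus C$ extends to a reflexive sheaf on the smooth surface $Y'$, and such a sheaf is locally free. This proves (ii). Assertion (iii) results from (ii) and Lemma \ref{centre}.
\end{proof}

\subsection{Resolutions that are not embedded}
\label{parexamples}

Both of the requirements in Theorem~\ref{criterion}~(ii) may fail.

\begin{ex}
A small resolution of the cone $\{xy=zw\}\subset\A^4$ is not embedded away from the origin. Indeed, the preimage of the centre of a blow-up is a divisor, whereas the preimage of the origin is a curve.
\end{ex}

The second example is built on a classical stably free module that is not free.

\begin{prop}
\label{segre}
There exist a closed subvariety $Y\subset\A^9_{\C}$ of codimension $2$ and a subscheme $C\subset Y$ whose blow-up is a resolution of $Y$ that is not embedded away from $C$.
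\end{prop}

\begin{proof}
View $\A^9_{\C}$ as the space of pairs $(M,y)$, where $M:\C^3\to\C^2$ is a linear map and $y\in\C^3$. Let $Y$ be the locus where $M$ has rank $\leq 1$, and let $C\subset Y$ be defined by the two entries of $My$. The variety
$$Y':=\{(M,y,\ell)\in\A^9_{\C}\times\P^1_{\C}\mid M(\C^3)\subset\ell\}$$
is the total space of a vector bundle on $\P^1_{\C}$. It is the closure of the graph of the map $(M,y)\mapsto[My]$ on $Y\setminus C$, hence it is the blow-up of $C$.

On the chart $\ell=[1:s]$, the rows of $M$ are $x$ and $sx$ for some $x\in\C^3$. This chart of $Y'$ is thus an affine space with coordinates $(s,x,y)$, which meets $Y\setminus C$ along $\{\sum_i x_iy_i\neq0\}$. There, the normal bundle of $Y$ is $\Hom(\Ker(M),\Coker(M))$. Since $\Coker(M)=\C^2/\ell$ is trivial on the chart, the normal bundle is dual to $\Ker(x)$.

If $Y'\to Y$ were embedded away from $C$, the bundle $\Ker(x)$ would extend to the whole chart, and so would be topologically trivial. We may restrict it to the sphere $S^5=\{(0,x,\bar x)\mid\sum_i|x_i|^2=1\}$. Its unitary frame bundle on this sphere is the fibration $U(3)\to S^5$ with fibre $U(2)$. This fibration is not trivial, because $\pi_4(U(3))=0$ and $\pi_4(U(2))=\Z/2$. This is a contradiction.
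\end{proof}

\subsection{From resolution to embedded resolution}
\label{parimplies}

If $V$ is an open subset of a variety, a blow-up is said to be \textit{$V$-admissible} if its centre is disjoint from $V$. We use three results of Raynaud and Gruson \cite[I, 5.1.4, 5.2.2 and 5.7.12]{RG}. First, a composition of $V$-admissible blow-ups is a $V$-admissible blow-up. Second, a vector bundle on $V$ extends to a vector bundle on some $V$-admissible blow-up. Third, a proper birational morphism that is an isomorphism above $V$ is dominated by a $V$-admissible blow-up.

\begin{thm}
\label{implies}
Assume $(R_d)$. There is a projective birational morphism $X'\to X$ that is an isomorphism above $X\setminus\Sing(Y)$, such that the strict transform $Y'$ of $Y$ is smooth and $X'$ is smooth along $Y'$. If $(R_n)$ also holds, one may take $X'$ smooth.
\end{thm}

\begin{proof}
Let $V$ be the smooth locus of $Y$. Choose a $V$-admissible blow-up of $Y$ to which the conormal bundle of $V$ extends, and let $Y_1$ be a resolution of this blow-up given by $(R_d)$.

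We use an argument of Koll\'ar and Witaszek \cite{KW} to dominate $Y_1$ by a smooth $V$-admissible blow-up of $Y$. Let $Y_2\to Y$ be a $V$-admissible blow-up dominating $Y_1$, and let $Y'\to Y_2$ be a resolution given by $(R_d)$. By Lemma \ref{centre}, the morphism $Y'\to Y_1$ is the blow-up of an ideal $\kb$ that is trivial on $V$. Let $Y''\to Y_2$ be the blow-up of $\kb\cdot\cO_{Y_2}$. The universal property of blow-ups gives birational morphisms $Y'\to Y''$ and $Y''\to Y'$, which are inverse to each other. It follows that $Y'\to Y_2$ is a $V$-admissible blow-up. Hence $Y'\to Y$ is the blow-up of a subscheme $C$ disjoint from $V$. As $Y'$ is smooth, the support of $C$ is $\Sing(Y)$.

Let $X_1\to X$ be the blow-up of $C$, with exceptional divisor $G$. The strict transform of $Y$ in $X_1$ is $Y'$, and the conormal bundle of $V=Y'\setminus G$ extends to $Y'$. The theorem now follows from Propositions \ref{key} and \ref{main}, applied to $(X_1,G,Y')$.
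\end{proof}

\section{Divisors in rational varieties}
\label{secrat}

We now drop the assumption that the prescribed model maps to the given subvariety (in \S\ref{parmodel}), and we deduce Theorems \ref{thB} and \ref{thC} (in \S\S\ref{parrational}--\ref{parruled}).

\subsection{Prescribing a birational model}
\label{parmodel}

The next lemma serves to place a prescribed model in a possibly singular ambient variety.

\begin{lem}
\label{coordinates}
Let $R$ be the local ring of a variety at a schematic point. Let $Y$ be a smooth projective variety whose function field is the residue field of $R$, and let $\cL$ be an ample line bundle on $Y$. There exist $\varphi_1,\dots,\varphi_r\in R$, with images $\bar\varphi_i$ in $k(Y)$, such that:
\begin{enumerate}[(i)]
\item the ring $R$ is a localization of $k[\varphi_1,\dots,\varphi_r]$;
\item the rational map $[1:\bar\varphi_1:\dots:\bar\varphi_r]$ is a closed embedding $Y\hookrightarrow\P^r$, given by sections of a power of $\cL$.
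\end{enumerate}
\end{lem}

\begin{proof}
Choose $\varphi_1,\dots,\varphi_s$ satisfying (i). For $a\gg0$, the line bundle $\cL^{\otimes a}$ is very ample and has a nonzero section $\sigma$ such that the $\bar\varphi_i\sigma$ are regular sections. Complete $\sigma,\bar\varphi_1\sigma,\dots,\bar\varphi_s\sigma$ to a spanning family of $H^0(Y,\cL^{\otimes a})$ by adding sections $\sigma_{s+1},\dots,\sigma_r$. For $i>s$, let $\varphi_i\in R$ be any lift of $\sigma_i/\sigma$.
\end{proof}

\begin{thm}
\label{model}
Assume $(R_n)$. Let $X_0$ be a variety of dimension $n$, and let $Y_0\subset X_0$ be a closed subvariety of codimension $c$ that is not contained in $\Sing(X_0)$. Let $Y$ be a smooth projective variety birational to $Y_0$. Then there exist a smooth projective variety $X$ containing $Y$ and a birational map $X\dashrightarrow X_0$ that is an isomorphism at the generic point of $Y$ and sends it to the generic point of $Y_0$.

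If $\cL$ is an ample line bundle on $Y$ and $m\gg0$, one may arrange that the conormal bundle of $Y$ in $X$ is $(\cL^{\otimes m})^{\oplus c}$.
\end{thm}

\begin{proof}
Apply Lemma \ref{coordinates} to the local ring $R$ of $X_0$ at the generic point of $Y_0$. Let $X_1\subset\P^r$ be the closure of $\Spec(k[\varphi_1,\dots,\varphi_r])\subset\A^r$. By Lemma \ref{coordinates} (i), the ring $R$ is the local ring of a point of $X_1$. By Lemma \ref{coordinates} (ii), the closure of this point is $Y$. In particular, $X_1$ is smooth at the generic point of $Y$.

Choose a hypersurface section $G\subset X_1$ not containing $Y$, such that $X_1$ is smooth along $V:=Y\setminus G$, and such that $\cL|_V$ and the conormal bundle of $V$ are trivial. One has $\cO_Y(G\cap Y)\simeq\cL^{\otimes a}$ for some $a\geq 1$. Both assertions now follow from Proposition~\ref{main} (i), applied to $\cE=(\cL^{\otimes j})^{\oplus c}$ for $0\leq j<a$.
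\end{proof}

\subsection{Embeddings in codimension one}
\label{parrational}

\begin{thm}
\label{rational}
Assume $(R_{d+1})$. Every smooth projective variety $Y$ of dimension~$d$ embeds in a smooth projective rational variety $X$ of dimension $d+1$. In characteristic~$0$, one may choose $X$ with a birational morphism to $\P^{d+1}$.
\end{thm}

\begin{proof}
The variety $Y$ is birational to a hypersurface in $\P^{d+1}$ \cite[I, Proposition~4.9]{Hartshorne}, so the first assertion follows from Theorem \ref{model}. In characteristic $0$, a general linear projection $Y\to\P^{d+1}$ is finite and birational onto its image. It is then a resolution of this image, and Corollary \ref{automatic} (i) gives the second assertion.
\end{proof}

\begin{rem}
The normal bundles obtained in Theorem \ref{model} are very negative. One cannot ask for $Y$ to be an ample divisor in Theorem \ref{rational}. If $k=\C$ and $d\geq 2$, the Lefschetz hyperplane theorem would force $Y$ to be simply connected.
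\end{rem}

\subsection{Exceptional divisors}
\label{parruled}

Abhyankar's theorem (\cite{Abhyankar}, see also \cite[VI, Theorem~1.2]{KollarRC}) states that the exceptional divisors of a proper birational morphism from a normal variety to a smooth variety are ruled.

\begin{thm}
\label{ruled}
Assume $(R_{d+1})$, and let $Y$ be a smooth projective variety of dimension $d\geq1$. The following assertions are equivalent.
\begin{enumerate}[(i)]
\item The variety $Y$ is ruled.
\item There is a resolution $X\to\P^{d+1}$ that is an isomorphism above the complement of a point $p$, and whose fibre above $p$ contains a divisor isomorphic to $Y$.
\item There is a smooth projective compactification $X$ of $\A^{d+1}$ such that $Y$ is isomorphic to an irreducible component of $X\setminus\A^{d+1}$.
\end{enumerate}
\end{thm}

\begin{proof}
To see that (ii) implies (iii), remove from $\P^{d+1}$ a hyperplane through $p$. If (iii) holds, consider the strict transform of $Y$ in the normalization of the graph of $X\dashrightarrow\P^{d+1}$. Either it maps birationally to the hyperplane at infinity, or it is exceptional over $\P^{d+1}$. In both cases it is ruled, which proves (i).

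Suppose now that $Y$ is birational to $W\times\P^1$. Let $p$ be the origin of a chart $\A^{d+1}\subset\P^{d+1}$ with coordinates $x_0,\dots,x_d$. Blow up $p$, and choose a hypersurface birational to $W$ in the exceptional divisor $\P^d$. Blowing up this hypersurface near its generic point defines a divisorial valuation $v$ of $k(x_0,\dots,x_d)$, with centre $p$ and residue field $k(W\times\P^1)\simeq k(Y)$. Let $R$ be its valuation ring, and let $\varphi_1,\dots,\varphi_r\in R$ be as in Lemma \ref{coordinates}.

Write $\varphi_i=h_i/h_0$, where $h_0,\dots,h_r$ are polynomials vanishing at $p$. Let $\mu_1,\dots,\mu_s$ be all the monomials in the $x_j$ of some degree $>v(h_0)$. Let $X_1\to\P^{d+1}$ be the blow-up of the subscheme with support $\{p\}$ defined by the $h_i$ and the $\mu_j$. Above $\A^{d+1}$, it is a closed subvariety of $\A^{d+1}\times\P^{r+s}$. The ring of its chart associated with~$h_0$ is
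$$k[x_0,\dots,x_d,\varphi_1,\dots,\varphi_r,\mu_1/h_0,\dots,\mu_s/h_0]\subset R.$$
By Lemma \ref{coordinates} (i), the local ring of $X_1$ at the centre of $v$ is $R$. The $x_j$ and the $\mu_j/h_0$ have positive valuation. Hence the closure of the centre of $v$ lies in $\{p\}\times\P^r$, and it is $Y$ by Lemma \ref{coordinates} (ii).

The projective variety $X_1$ thus contains $Y$ in its fibre above $p$, and it is smooth at the generic point of $Y$. Choose a hypersurface section $G\subset X_1$ not containing $Y$, such that $X_1$ is smooth along $Y\setminus G$ and the conormal bundle of $Y\setminus G$ is trivial. Both $\Sing(X_1)$ and $G\cap Y$ lie above $p$. The resolution $X\to X_1$ given by Proposition~\ref{main}~(i) therefore satisfies (ii).
\end{proof}

\section{Compactifications}
\label{seccomp}

In this section, $k$ has characteristic $0$ and we use the notation of \S\ref{introcomp}. We prove the first half of Theorem \ref{thD} in \S\ref{parcompact}. The second half is a statement on extensions of vector bundles, which we treat in \S\S\ref{parstable}--\ref{parunstable}.

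\subsection{The criterion}
\label{parcompact}

\begin{thm}
\label{compact}
The compactification $Y$ of $V$ extends to $U$ if and only if the normal bundle of $V$ in $U$ extends to a vector bundle on $Y$. In this case, and if $Y\setminus V$ is snc, one may choose the compactification of $U$ so that its boundary is an snc divisor transverse to $Y$.
\end{thm}

\begin{proof}
The condition is clearly necessary. For the converse, let $H$ be an ample effective divisor with support $Y\setminus V$, so that $\cO(V)=\bigcup_aH^0(Y,\cO_Y(aH))$. Choose generators $\varphi_1,\dots,\varphi_s$ of the $k$-algebra $\cO(U)$. Let $a$ be such that $aH$ is very ample and the $\varphi_i|_V$ belong to $H^0(Y,\cO_Y(aH))$. Since $\cO(U)\to\cO(V)$ is surjective, there are $\varphi_{s+1},\dots,\varphi_r\in\cO(U)$ such that $1,\varphi_1,\dots,\varphi_r$ restrict to a spanning family of $H^0(Y,\cO_Y(aH))$.

These functions embed $U$ as a closed subvariety of $\A^r$. Let $X_1$ be its closure in~$\P^r$, and let $G\subset X_1$ be the hyperplane section at infinity. Then $X_1\setminus G=U$, and the closure of $V$ in $X_1$ is $Y$. We conclude by Proposition \ref{main}.
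\end{proof}

\begin{cor}
\label{affinespace}
Every smooth projective variety $Y$ of dimension $d\geq 1$ is a divisor in a smooth projective compactification of $\A^{d+1}$.
\end{cor}

\begin{proof}
Choose a finite morphism $\rho:Y\to\P^d$. Let $k[x]=k[x_1,\dots,x_d]$ be the ring of a chart $\A^d\subset\P^d$, and let $z\in\cO(\rho^{-1}(\A^d))$ generate $k(Y)$ over $k(x)$. There is a nonzero $g\in k[x]$ such that $V:=\rho^{-1}(\A^d\setminus\{g=0\})$ has ring $k[x,1/g,z]$. It is the complement of an ample divisor in $Y$.

We embed $V$ in $\A^{d+1}$ by a well-known trick. Set $z':=z+1/g$. The element $1/g=z'-z$ is integral over $k[x,z']$. Since this ring contains $g$, it contains $1/g$. So $\cO(V)=k[x,z']$, and $V$ is a closed hypersurface in $\A^{d+1}$. As line bundles on $V$ extend to $Y$, Theorem \ref{compact} applies.
\end{proof}

\subsection{Vector bundles of large rank}
\label{parstable}

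Suslin's cancellation theorem \cite{Suslin} asserts that two stably isomorphic vector bundles of rank $\geq d$ on an affine variety of dimension~$d$ over an algebraically closed field are isomorphic.

\begin{lem}
\label{stable}
Every vector bundle $N$ of rank $c\geq d$ on $V$ extends to a vector bundle on $Y$.
\end{lem}

\begin{proof}
Let $H$ be an ample divisor with support $Y\setminus V$, and let $\cG$ be a coherent sheaf on $Y$ extending $N$. Choose an exact sequence
$$0\to\cS\to\cL_{2d-1}\to\dots\to\cL_0\to\cG\to0,$$
where the $\cL_i$ are direct sums of line bundles of the form $\cO_Y(aH)$. As $Y$ is smooth of dimension $d$, the sheaf $\cS$ is locally free. On the affine variety $V$, the sequence splits and the $\cL_i$ are trivial. Hence $\cS|_V$ and $N$ become isomorphic after adding trivial bundles to them.

This property persists if we add trivial summands to $\cS$ and twist it by a multiple of $H$. We may thus assume that $\cS$ is globally generated of rank $\geq c$. A globally generated bundle of rank $>d$ on $Y$ has a nowhere vanishing section \cite[II, Exercise~8.2]{Hartshorne}. Since $c\geq d$, we get an exact sequence $0\to\cO_Y^{\oplus q}\to\cS\to\cQ\to0$, where $\cQ$ is a vector bundle of rank $c$. It splits on $V$, so $\cQ|_V$ is stably isomorphic to $N$. Suslin's theorem shows that $\cQ|_V\simeq N$.
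\end{proof}

\subsection{Vector bundles of small rank}
\label{parunstable}

The next lemma is the argument of Koll\'ar~\cite{Trento}, written in arbitrary dimension.

\begin{lem}
\label{trento}
For all $d\geq 2$ and $b\geq 1$, there is a hypersurface $D\subset\P^d$ all of whose closed subvarieties of positive dimension have degree divisible by $b$.
\end{lem}

\begin{proof}
Set $q:=(d-1)!\,b$. Let $\nu:\P^{d-1}\to\P^d$ be the finite morphism given by $d+1$ general forms of degree $q$, and let $D$ be its image.

As $q\geq d-1$, any $d$ distinct points of $\P^{d-1}$ impose independent conditions on forms of degree $q$. The condition that the $(d+1)\times d$ matrix of the values of $d+1$ forms at these points has rank $\leq1$ therefore has codimension $d(d-1)$. This is also the dimension of the space of $d$-tuples of points. Since $\nu$ is general, only finitely many $d$-tuples of distinct points are mapped to a single point. Hence all but finitely many fibres of $\nu$ have at most $d-1$ points.

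Let $W\subset D$ be a closed subvariety of dimension $e\geq 1$, and let $W'$ be an irreducible component of $\nu^{-1}(W)$ dominating $W$. As $k$ has characteristic $0$, the degree $\delta$ of $W'\to W$ is at most $d-1$, so it divides $(d-1)!$. The projection formula gives $\delta\deg(W)=q^e\deg(W')$, and $b$ divides $\deg(W)$.
\end{proof}

\begin{prop}
\label{unstable}
For all $d\geq 3$, there exist a hypersurface $D\subset\P^d$ and a vector bundle of rank $d-1$ on $\P^d\setminus D$ that does not extend to a vector bundle on $\P^d$.
\end{prop}

\begin{proof}
We identify the groups $\CH^i(\P^d)$ with $\Z$ by means of the degree. By the Riemann--Roch theorem \cite[\S 15.2]{Fulton}, there is a polynomial $Q\in\Q[T_1,\dots,T_{d-1}]$ such that
\begin{equation}
\label{RR}
\chi(\P^d,\cG)=Q(c_1(\cG),\dots,c_{d-1}(\cG))+\frac{(-1)^{d-1}}{(d-1)!}\,c_d(\cG)
\end{equation}
for all coherent sheaves $\cG$ of rank $d-1$ on $\P^d$. Choose $b\geq 1$ such that $bQ$ has integral coefficients, and let $D$ be as in Lemma \ref{trento}.

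Let $\cG_0$ be the cokernel of the map $\cO_{\P^d}(-1)\to\cO_{\P^d}^{\oplus d}$ given by $d$ linear forms that cut out a point of $D$. It is locally free of rank $d-1$ on $\P^d\setminus D$, and $c_i(\cG_0)=1$ for $1\leq i\leq d$. Suppose that a vector bundle $\cG$ on $\P^d$ is isomorphic to $\cG_0$ on $\P^d\setminus D$. By the localization exact sequence \cite[Proposition 1.8]{Fulton}, the class $c_i(\cG)-c_i(\cG_0)$ is represented by a cycle of dimension $d-i$ on $D$. Our choice of $D$ implies that $c_i(\cG)\equiv1\pmod b$ for $1\leq i\leq d-1$. The values of $Q$ at the Chern classes of $\cG$ and of~$\cG_0$ thus differ by an integer.

On the other hand, $c_d(\cG)=0$ because $\cG$ is locally free of rank $d-1$. Comparing (\ref{RR}) for $\cG$ and $\cG_0$ shows that $1/(d-1)!$ is an integer, which is absurd.
\end{proof}

\begin{thm}
\label{range}
Let $c,d\geq 1$. The compactification $Y$ extends to $U$ for all triples $(U,V,Y)$ in which $V$ has dimension $d$ and codimension $c$ if and only if $c=1$ or $c\geq d$.
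\end{thm}

\begin{proof}
If $c=1$, the normal bundle of $V$ is a line bundle, and it extends to $Y$. If $c\geq d$, it extends by Lemma \ref{stable}. In both cases, Theorem \ref{compact} applies.

Suppose that $2\leq c<d$. Proposition \ref{unstable} provides a hypersurface $D\subset\P^{c+1}$ and a vector bundle $N_0$ of rank $c$ on $\P^{c+1}\setminus D$ that does not extend to $\P^{c+1}$. Define
$$Y:=\P^{c+1}\times\P^{d-c-1}\quad\textrm{and}\quad V:=(\P^{c+1}\setminus D)\times\A^{d-c-1}.$$
Let $N$ be the pull-back of $N_0$ to $V$, and let $U$ be the total space of $N$. It is a smooth affine variety in which the zero section $V$ has normal bundle $N$. An extension of $N$ to $Y$ would restrict on $\P^{c+1}\times\{0\}$ to an extension of $N_0$. By Theorem \ref{compact}, the compactification $Y$ does not extend to $U$.
\end{proof}

\end{document}
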